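# A Compiler for Unitary Quantum Circuits with Almost Constant Overhead

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the logarithmic cost of translating a quantum circuit into Clifford+T gates can be avoided without measurements. A circuit of $G$ gates from any fixed finite set can be approximated within $\varepsilon$ by a unitary Clifford+T circuit of size $O(3^{\log^* G}G+\log^2 G\,\log(1/\varepsilon))$. For arbitrary one- and two-qubit gates and inverse-polynomial error, size $O(8^{\sqrt{\log\log G}}\,G)$ suffices. The standard bound for unitary circuits is $O(G\log(G/\varepsilon))$, and the recent compiler with constant overhead uses adaptive circuits. Our compiler approximates each gate coarsely, corrects the residuals exactly in long blocks, and then repeats the procedure on the gates that the correction introduces.

**Keywords:** Quantum Circuits, Gate Synthesis, Solovay–Kitaev Theorem, Residual Correction, Amplitude Amplification.

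**MSC Classification:** 81P68, 68Q12, 68Q06

## 1 Introduction

Quantum algorithms are designed with whatever one- and two-qubit gates are convenient. Fault-tolerant hardware and complexity theory work instead with a fixed discrete set, usually
$$\mathcal C=\{H,\;T,\;T^\dagger,\;\mathrm{CNOT}\}.$$
The cost of passing from the first description to the second determines how far circuit size depends on the gate set.

Let $U$ be the unitary computed by a circuit with $G$ gates. We look for a small circuit $C$ over $\mathcal C$, with some number $a$ of ancillas, such that for some real $\gamma$
$$\big\|\,C(\psi\otimes|0^a\rangle)-e^{i\gamma}(U\psi)\otimes|0^a\rangle\,\big\|\le\varepsilon\quad\text{for all unit vectors }\psi. \tag{1}$$
We then say that $C$ *implements* $U$ with error $\varepsilon$, and *exactly* if $\varepsilon=0$. Gates may act on any pair of qubits. Every gate is counted, including those that prepare and clean ancillas.

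The textbook solution approximates each gate within $\varepsilon/G$. With optimal single-qubit synthesis it uses $O(G\log(G/\varepsilon))$ gates, so a factor $\log G$ remains even at constant error. Zhang, Tan, Kothari, Gosset and Gidney (2026) recently removed this factor, at inverse-polynomial error, for *adaptive* circuits, in which measurement outcomes decide which gates are executed. Deferring the measurements does not in general preserve such a bound, because a unitary circuit must contain the gates of rarely visited branches too. To our knowledge, the textbook bound is still the best published one for general unitary circuits. We show that its logarithm is unnecessary.

Our first result concerns a change of gate set. If the gates of the original circuit come from a fixed finite set, then (1) holds with
$$O\big(3^{\log^* G}\,G+\log^2G\,\log(1/\varepsilon)\big)$$
gates. Here logarithms have base 2, and $\log^*G$ is the number of times the logarithm must be applied to bring $G$ to at most 1. The overhead is thus $O(3^{\log^*G})$ for every $\varepsilon\ge 2^{-G/\log^2G}$. Nothing is assumed about the entries of the gates. At inverse-polynomial error, only $O(\log G\,(\log\log G)^2)$ ancillas are used.

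Our second result allows all $G$ gates to be different. At inverse-polynomial error we obtain
$$O\big(8^{\sqrt{\log\log G}}\,G\big)=G\,(\log G)^{o(1)}$$
gates.

Both results come from an exact transformation that makes continuous gates scarcer or weaker. Suppose that only one gate in $b$ is a continuous rotation. We can then afford $O(b)$ discrete gates per rotation, which leaves residual rotations of size $2^{-b}$. A block of $2^b$ such residuals can be corrected exactly by running the block three times. If few distinct angles occur, the correction needs only $\mathrm{poly}(b)$ new rotations. The density of rotations therefore falls exponentially while the circuit grows by a constant factor, and the transformation can be applied to its own output.

Size $\Omega(G)$ is needed already for $G$ Hadamard gates on distinct qubits, so the first bound is optimal up to the factor $3^{\log^*G}$ in the stated range of $\varepsilon$. We do not obtain $O(G)$, and whether unitary circuits admit constant overhead remains open. Our statements concern circuit size, and we have not optimized the constants.

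**Related literature.** Polylogarithmic overhead goes back to the Solovay–Kitaev theorem (Kitaev, 1997; Dawson and Nielsen, 2006). Logarithmic overhead follows from Harrow, Recht and Chuang (2002) and Bourgain and Gamburd (2012). Kliuchnikov, Maslov and Mosca (2013) and Ross and Selinger (2016) give synthesis algorithms. Random mixing of approximations improves the leading constant (Campbell, 2017; Hastings, 2017). Adaptive use of prepared rotation states appears in Jones et al. (2012), and the closest work to ours is the adaptive compiler of Zhang et al. (2026).

Unitary circuits were known to do better in special cases. Catalysts give constant overhead for suitable gates with algebraic entries (Amy et al., 2023). Equal rotations acting *in parallel* can share their cost through a Hamming weight computation (Gidney, 2018; Gosset, Kothari and Wu, 2024). We need neither algebraic entries nor parallelism in the input.

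The components of our construction are known. The gadget for weak rotations is a variant of the fractional-query gadget of Cleve et al. (2009), and oblivious amplitude amplification is due to Berry et al. (2014). Zeng et al. (2025) compensate the error of a cheap circuit by a linear combination of unitaries. Grouping numbers by blocks of digits is a device of Pippenger (1976). Treating the residual of an approximation with the same method is familiar from twicing (Tukey, 1977) and from the Solovay–Kitaev recursion. Høyer and de Wolf (2002) and Belovs, Jeffery and Yolcu (2024) remove logarithmic factors from other quantum constructions. Our contribution is to combine these components into exact transformations that can be iterated.

**Organization of the paper.** Section 2 builds the compiler for finite gate sets and states its guarantees. Section 3 treats arbitrary gates. Section 4 gives applications. The main proofs are in Appendices A and B, and the lemmas they share are in Appendix C.

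## 2 The Compiler

Write $X,Y,Z$ for the Pauli matrices and
$$R(\theta)=e^{i\theta Z}=\cos\theta\,I+i\sin\theta\,Z .$$
A *rotation circuit* consists of gates from $\mathcal C$, called *discrete gates*, and of gates $R(\theta)$, called *rotations*. Inverting a rotation circuit preserves the number of gates of each kind. The gates $X$, $Z$, controlled-$Z$ and Toffoli have exact circuits of constant size over $\mathcal C$.

Up to a global phase, every one- or two-qubit gate is a rotation circuit of bounded size (Barenco et al., 1995). We may therefore start from a rotation circuit with $O(G)$ gates. All intermediate circuits will be rotation circuits, and approximation error enters only at the very end.

### 2.1 The Compiled Circuit

The compiler works in rounds. A round has an integer parameter $b\ge1$ and three steps.

**First step: coarse approximation.** Replace each rotation by $O(b)$ discrete gates and three *residual* rotations whose angles are at most $2^{-b-1}$ in absolute value. This is an exact identity up to phase (Lemma C.1).

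**Second step: correction of the residuals.** Cut the circuit into consecutive blocks. A block with $q$ residuals has the form
$$V_qR_qV_{q-1}\cdots V_1R_1V_0, \tag{2}$$
where $R_j$ is $R(\delta_j)$ on some qubit and the $V_j$ are subcircuits. Give each $R_j$ its own control qubit. Choose angles $\varphi_j,\varphi_j'$ and numbers $\rho_j>0$ with
$$\cos\varphi_j\cos\varphi_j'=\rho_j\cos\delta_j,\qquad \sin\varphi_j\sin\varphi_j'=\rho_j\sin\delta_j,\qquad \prod_{j=1}^q\rho_j=\frac12. \tag{3}$$
The smallness of the residuals makes this possible with $q=2^b$.

Let $W$ be the following circuit:

1. Apply $e^{i\varphi_jX}$ to the $j$th control qubit, for every $j$.
2. Run (2), with each $R_j$ replaced by the gate $iZ$ controlled on the $j$th control qubit.
3. Apply $e^{-i\varphi_j'X}$ to the $j$th control qubit, for every $j$.

Let $F$ be the reflection $I-2|0^q\rangle\langle0^q|$ on the control qubits. Then
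$$WFW^\dagger FW \tag{4}$$
implements the block exactly (Lemma C.2).

**Third step: batching.** The residuals in (2) were scattered through the block. In (4), they have been replaced by six parallel layers of rotations on the control qubits. Within a layer, all rotations with the same angle can be applied together using $O(b)$ rotations (Lemma C.3).

The control qubits return exactly to $|0\rangle$, so all blocks of a round can share them. The output is again a rotation circuit. Since it has far fewer rotations, the next round can use an exponentially larger $b$.

### 2.2 Assumptions and Size of the Compiled Circuit

**Assumption 1.** The unitary $U$ is computed by a circuit of $G\ge2$ one- and two-qubit gates, among which at most $m$ distinct matrices occur.

The matrices are arbitrary and may depend on $G$. The constants in this section depend only on $m$. Assumption 1 is used in the third step, which saves rotations only when angles repeat. Each round creates new angles, but their number grows much more slowly than the block length.

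We first describe the circuit obtained after the last round.

**Proposition 2.1.** *Let Assumption 1 hold, and let $r$ be a power of two with $2\le r\le G$. Then $U$ is implemented exactly by a rotation circuit with*
$$O\big(3^{\log^*r}\,G\big)\ \text{discrete gates},\qquad O\Big(\frac Gr\log^2r\Big)\ \text{rotations},\qquad O(r)\ \text{ancillas}.$$

The parameter $r$ is the block length of the last round. There are at most $\log^*r$ rounds, and the base 3 comes from the three passes in (4). The surviving rotations are few enough to be synthesized one at a time.

**Proposition 2.2.** *Let Assumption 1 hold, let $0<\varepsilon\le1/2$, and put $t=\log(G/\varepsilon)$. Then $U$ is implemented with error $\varepsilon$ by a unitary circuit over $\mathcal C$ with*
$$O\big(3^{\log^*G}\,G+\log^2G\,\log(1/\varepsilon)\big)$$
*gates and $O(\min\{G,\,t\log^2t\})$ ancillas.*

Both propositions are proved in Appendix A.

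## 3 The Compiler for Arbitrary Gates

When all angles differ, the third step saves nothing. One can force repetitions by splitting the binary expansion of each angle into short groups of digits. The groups must be short compared with the logarithm of the block length. In the early rounds the blocks are short, so treating all $\Theta(\log G)$ relevant digits would cost too much.

We therefore treat only some of the digits in each round. Suppose that all angles are at most $2^{-s}$ in absolute value, and fix an integer $\lambda\ge2$.

**First step: rounding.** Write $R(\theta)=R(\theta-\delta)R(\delta)$. Choose $\delta$ so that its control angles in (3) have $\lambda s+1$ binary digits and $|\theta-\delta|\le2^{-\lambda s}$. The factor $R(\theta-\delta)$ is left for later rounds.

**Second step: correction.** Apply (4) to blocks of at most $2^{s-1}$ factors $R(\delta)$. The postponed factors are treated as parts of the subcircuits $V_j$.

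**Third step: batching by digits.** Split the control angles into groups of $s/2$ digits. Each group takes far fewer values than the block length, so batching applies. The few rotations that this creates are approximated coarsely, leaving residuals of size at most $2^{-\lambda s}$.

A round multiplies $s$ by $\lambda$. It multiplies the existing gate counts by a constant and adds $O(\lambda)$ discrete gates per rotation. Balancing $\lambda$ against the number of rounds gives the following result.

**Proposition 3.1.** *Fix $c>0$. Let $U$ be computed by a circuit of $G\ge4$ arbitrary one- and two-qubit gates. Then $U$ is implemented with error $G^{-c}$ by a unitary circuit over $\mathcal C$ with*
$$O\big(8^{\sqrt{\log\log G}}\,G\big)$$
*gates and $O(G)$ ancillas. The constants depend only on $c$.*

The proof is in Appendix B.

## 4 Main Applications

**Transfer of circuit lower bounds.** Suppose that a Boolean function of $n$ bits needs Clifford+T circuits of size $n(\log n)^\alpha$, with $\alpha>0$, to be computed with error probability at most $0.4$. By Proposition 2.2, computing it with error probability $1/3$ over any fixed finite set of one- and two-qubit gates requires size $\Omega(n(\log n)^\alpha/3^{\log^*n})$. By Proposition 3.1, it requires size $n(\log n)^{\alpha-o(1)}$ even with arbitrary two-qubit gates. Gate-by-gate compilation gives no superlinear conclusion when $\alpha\le1$.

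**Randomized Hamiltonian simulation.** The method of Campbell (2019) produces a sequence of $G$ gates $e^{\pm i\tau P_j}$, where the $P_j$ are Pauli operators and $\tau$ is a common step size. These gates need not commute, so they cannot simply be batched. If the $P_j$ have bounded weight, Assumption 1 holds. Each sampled sequence then has a unitary Clifford+T implementation of size $O(3^{\log^*G}G)$ at inverse-polynomial error, uniformly in $\tau$.

**Circuits with few continuous gates.** Take $r$ to be the largest power of two not exceeding $G$ in Proposition 2.1. Every circuit over a fixed finite gate set is then implemented *exactly* by $O(3^{\log^*G}G)$ Clifford+T gates and only $O(\log^2G)$ rotations. Any later increase in precision affects only these rotations.

# Appendix

We use the following published result.

**Fact 1** (Harrow, Recht and Chuang, 2002; Bourgain and Gamburd, 2012). *For every $A\in SU(2)$ and $0<\eta\le1/2$ there is $V\in SU(2)$ with $\|A-V\|\le\eta$ that equals, up to phase, a product of $O(\log(1/\eta))$ gates from $\{H,T,T^\dagger\}$. The constant is absolute.*

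The first paper derives this conclusion from a spectral gap. The second proves the gap for dense subgroups generated by finitely many matrices with algebraic entries. This covers the determinant-one multiples of $H$ and $T$.

Each round below implements the entire unitary of the previous circuit, acting on its old ancillas as well, with new ancillas that start and end in $|0\rangle$. Exact implementations in this sense compose. No circuit is ever applied under a control, so all phases remain global.

## A Analysis for Finite Gate Sets

### A.1 Proof of Proposition 2.1

Start from a rotation circuit for $U$ with at most $D_0=O(G)$ discrete gates, $N_0=O(G)$ rotations and $k_0=O(m)$ distinct angles, where $k_0\ge1$. Put $b=\log r$.

**Choice of parameters.** Let $y(x)=\lceil2\log x\rceil$. Fix an integer $B\ge\max\{32,k_0\}$, depending only on $m$, such that every integer $x\ge B$ satisfies
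$$32\,y(x)^2\le x,\qquad 288\,y(x)\le x,\qquad 96x^3\le2^x. \tag{5}$$
If $b<B$, then $r$ is bounded and the initial circuit already has the required properties. Assume $b\ge B$.

Define $x_0=b$ and $x_{i+1}=y(x_i)$. Keep the terms that precede the first one smaller than $B$, and list them in increasing order as
$$B\le b_1<\dots<b_L=b .$$
Then $b_\ell=y(b_{\ell+1})$ for $\ell<L$. Also $y(b_1)<B$, so $b_1\le2^{B/2}$ is bounded.

We claim that $L\le\log^*r$. Write $\log^{(i)}$ for the $i$-fold logarithm, and let $i^*\ge1$ be the largest index with $\log^{(i^*)}r\ge3$. If $x\le4v$ and $\log v\ge3$, then
$$y(x)\le2\log v+5\le4\log v .$$
By induction, $x_{i-1}\le4\log^{(i)}r$ for $1\le i\le i^*$. Since $\log^{(i^*)}r<8$, we get $x_{i^*-1}<32\le B$. Hence $L<i^*\le\log^*r$.

**The rounds.** Apply Lemma A.1 below with parameters $b_1,\dots,b_L$ in turn. Let $D_\ell,N_\ell,k_\ell$ be the bounds that it gives after round $\ell$. Set
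$$M=b_1N_0+r=O(G).$$
We show by induction that
$$k_{\ell-1}\le b_\ell\quad\text{and}\quad N_{\ell-1}b_\ell\le M\qquad(1\le\ell\le L). \tag{6}$$
This holds for $\ell=1$. If it holds for some $\ell\le L$, then Lemma A.1 gives
$$k_\ell\le32b_\ell^2,\qquad N_\ell\le144\,b_\ell M2^{-b_\ell}+48b_\ell^2. \tag{7}$$
Suppose $\ell<L$, and write $x=b_{\ell+1}$ and $y=b_\ell=y(x)$. The first inequality in (5) gives $k_\ell\le x$. We have $2^y\ge x^2$, $y\le x$ and $2^x\le r\le M$. The other two inequalities in (5) therefore give
$$N_\ell\,x\le\frac{144\,y}{x}M+48x^3\le\frac M2+\frac{2^x}2\le M .$$
This proves (6).

**The counts.** By (6) and Lemma A.1,
$$D_\ell\le3D_{\ell-1}+2C_1M .$$
It follows that
$$D_L\le3^L(D_0+C_1M)=O(3^{\log^*r}G).$$
Taking $\ell=L$ in (7) and using $r\le G$ gives $N_L=O(Gb^2/r)$. Finally, the $b_\ell$ are distinct integers, so the number of ancillas is $\sum_\ell O(2^{b_\ell})=O(r)$. ∎

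**Lemma A.1.** *There is an absolute constant $C_1$ with the following property. Consider a rotation circuit with at most $D$ discrete gates, $N$ rotations and $k\ge1$ distinct angles. For every integer $b\ge1$, it is implemented exactly, using $O(2^b)$ new ancillas, by a rotation circuit with at most $D'$ discrete gates, $N'$ rotations and $k'$ distinct angles, where*
$$D'=3D+C_1(Nb+2^b),\qquad N'=48kb\,(3N2^{-b}+1),\qquad k'=32kb .$$

*Proof.* If there are no rotations, keep the circuit. Otherwise apply Lemma C.1 to every rotation, using the same replacement for equal angles. The result has $D+O(Nb)$ discrete gates and at most $3N$ rotations.

Put $q=2^b$. Append fewer than $q$ rotations $R(0)$ so that the number of rotations is a multiple of $q$. The angles now take at most $3k+1\le4k$ values, and each angle $\delta$ satisfies $|\delta|\le1/(2q)$. Cut the circuit into at most $3N/q+1$ consecutive blocks with exactly $q$ rotations each.

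Let $\rho=2^{-1/q}$. For each angle $\delta$,
$$|\cos\delta|+|\sin\delta|\le1+|\delta|\le e^{1/(2q)}\le\rho^{-1}.$$
We may therefore define $\varphi$ and $\varphi'$ by
$$\varphi-\varphi'=\arccos\big(\rho(\cos\delta+\sin\delta)\big),\qquad \varphi+\varphi'=\arccos\big(\rho(\cos\delta-\sin\delta)\big).$$
Take cosines, then add and subtract the two equations. This gives
$$\cos\varphi\cos\varphi'=\rho\cos\delta,\qquad \sin\varphi\sin\varphi'=\rho\sin\delta .$$
Since $\rho^q=1/2$, condition (3) holds in every block. The pair $(\varphi,\varphi')$ depends only on $\delta$, and not on the block.

Apply Lemma C.2 to each block. The discrete gates already present are tripled, and each block receives $O(q)$ further discrete gates and six layers of $q$ rotations. Each layer has at most $4k$ distinct angles. By Lemma C.3, it can be replaced by $O(q)$ discrete gates and at most $4k(b+1)\le8kb$ rotations.

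The total number of discrete gates is $3D+O(Nb)+O(N+q)$. There are at most $48kb$ rotations per block. Every new angle has the form $\pm2^i\varphi$ or $\pm2^i\varphi'$ with $0\le i\le b$, so at most $16k(b+1)\le32kb$ angles occur. All blocks can reuse the same $O(q)$ ancillas. ∎

### A.2 Proof of Proposition 2.2

We have $t\ge2$. Let $r$ be the largest power of two not exceeding $\min\{G,t\log^2t\}$, so that $r\ge2$. Proposition 2.1 gives an exact implementation with $O(3^{\log^*G}G)$ discrete gates, $O(r)$ ancillas and at most $N$ rotations, where
$$1\le N=O\big((G/r)\log^2r\big).$$
Use Fact 1 to approximate each rotation within $\varepsilon/N$. By the triangle inequality, the resulting circuit over $\mathcal C$ has error at most $\varepsilon$. The replacements cost $O(N\log(N/\varepsilon))$ gates.

If $t\log^2t\le G$, then $r>\tfrac12t\log^2t$ and $\log r=O(\log t)$. Thus $N=O(G/t)$ and $\log(N/\varepsilon)=O(t)$, so the replacements cost $O(G)$.

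Otherwise $r>G/2$ and $N=O(\log^2G)$. The replacements then cost $O(G+\log^2G\,\log(1/\varepsilon))$. ∎

## B Analysis for Arbitrary Gates

### B.1 Proof of Proposition 3.1

We may assume that $G$ exceeds a constant depending on $c$, since Fact 1 handles bounded $G$ gate by gate. Put
$$u=\sqrt{\log\log G},\qquad\lambda=2^{\lceil u\rceil},$$
and let $\sigma$ be the largest even integer not exceeding $\log G$. Choose a positive even integer $s_0=O(u)$ such that
$$400\lambda s^2\le2^{s/2}\quad\text{for all }s\ge s_0 .$$
For large $G$ we have $s_0\le\sigma$.

Write $U$ as a rotation circuit of size $O(G)$, and apply Lemma C.1 with $b=s_0$ to each rotation. This gives an exact implementation with at most $D_0=O(uG)$ discrete gates and at most $N_0=O(G)$ rotations. All angles are at most $2^{-s_0}$ in absolute value. Take the upper bound $N_0$ to be at least $G$.

Define $s_{i+1}=\min\{\lambda s_i,\sigma\}$. Apply Lemma B.1 below with $s=s_0,s_1,\dots$, stopping after the first application with $s=\sigma$. In the application with $s=s_i$, use the upper bound $N=4^iN_0$, which is at least $G\ge2^{s_i}$. Each $s_i$ is even and at least $s_0$, and each application supplies the bound on the angles needed for the next one.

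The number $L$ of applications satisfies
$$L\le\Big\lceil\frac{\log\sigma}{\log\lambda}\Big\rceil+1\le u+2 .$$
The number of discrete gates at the end is at most
$$3^LD_0+C_2\lambda N_0\sum_{i=0}^{L-1}3^{L-1-i}4^i\;\le\;3^LD_0+C_2\lambda\,4^LN_0\;=\;O(8^uG).$$
The number of ancillas is $\sum_iO(2^{s_i})=O(G)$.

At most $4^LN_0=O(4^uG)$ rotations remain, each with angle at most $2^{-\lambda\sigma}$ in absolute value. Delete them. Since $\|R(\theta)-I\|\le|\theta|$, the error is $O(4^uG\,2^{-\lambda\sigma})$. We have $\sigma\ge\log G-2$ and $\lambda\to\infty$, so this is at most $G^{-c}$ for large $G$. ∎

**Lemma B.1.** *There is an absolute constant $C_2$ with the following property. Let $\lambda\ge2$ be an integer, and let $s$ be a positive even integer with $400\lambda s^2\le2^{s/2}$. Let $N\ge2^s$. Consider a rotation circuit with at most $D$ discrete gates and at most $N$ rotations, all with angles of absolute value at most $2^{-s}$.*

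*This circuit is implemented exactly, using $O(2^s)$ new ancillas, by a rotation circuit with at most $3D+C_2\lambda N$ discrete gates and at most $4N$ rotations, all with angles of absolute value at most $2^{-\lambda s}$.*

*Proof.* We may assume that there is at least one rotation.

**Rounding.** The function $g(\varphi)=\arctan(\tan^2\varphi)$ is an increasing bijection of $[0,\pi/4]$, and
$$g'(\varphi)=\frac{\sin2\varphi}{1-\frac12\sin^22\varphi}\le2 .$$
Given a rotation $R(\theta)$, let $\kappa\in\{-1,1\}$ satisfy $\theta=\kappa|\theta|$. Round $g^{-1}(|\theta|)$ down to a multiple $\varphi$ of $2^{-\lambda s-1}$, and put
$$\delta=\kappa g(\varphi),\qquad \varphi'=\kappa\varphi,\qquad \rho=\frac1{\cos\delta+|\sin\delta|}.$$
Then $|\delta|\le2^{-s}$ and $|\theta-\delta|\le2^{-\lambda s}$. Since $\tan|\delta|=\tan^2\varphi$, we have $\cos^2\varphi=\rho\cos\delta$ and $\sin^2\varphi=\rho|\sin\delta|$. Thus the first two equations in (3) hold, and $e^{-|\delta|}\le\rho\le1$.

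Replace $R(\theta)$ by $R(\theta-\delta)R(\delta)$. Call the first factor *postponed* and the second *active*.

**Correction.** Cut the circuit into consecutive blocks with $2^{s-1}$ active rotations each, except that the last block may have fewer. There are at most
$$2N2^{-s}+1\le3N2^{-s}$$
blocks. In each block, the product $\alpha$ of the numbers $\rho$ lies in $[e^{-1/2},1]$, and $e^{-1/2}>1/2$.

Append to the block one further rotation $R(0)$, with parameters
$$\varphi=\arccos\frac1{2\alpha},\qquad\varphi'=0,\qquad\rho=\frac1{2\alpha}.$$
Now all of (3) holds. Apply Lemma C.2, with the postponed rotations included in the subcircuits $V_j$. In total this produces $3D+O(N)$ discrete gates, at most $3N$ postponed rotations, and six layers of rotations per block.

**Batching.** Consider one layer in a block with $p\le2^{s-1}$ active rotations. Set aside the entry that belongs to the appended $R(0)$. Every other angle is, up to sign, a number in $[0,1)$ with $\lambda s+1$ binary digits.

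Split these digits into at most $2\lambda+1\le3\lambda$ groups of at most $s/2$ consecutive digits. The layer becomes a product of at most $3\lambda$ layers, each with at most $2^{s/2+1}$ distinct angles. By Lemma C.3, each of these costs $O(p)$ discrete gates and at most $s\,2^{s/2+1}$ rotations.

Including the entry set aside, the original layer costs $O(\lambda p)$ discrete gates and at most $7\lambda s2^{s/2}$ rotations. Over all layers and blocks, there are $O(\lambda N)$ new discrete gates. The number of new rotations is at most
$$3N2^{-s}\cdot6\cdot7\lambda s2^{s/2}=126\,\lambda s\,2^{-s/2}N\le\frac N{3s}.$$

Apply Lemma C.1 with $b=\lambda s$ to each new rotation. This costs $O(\lambda N)$ discrete gates and leaves at most $N/s\le N$ rotations, with angles of absolute value at most $2^{-\lambda s}$. Together with the postponed rotations, there are at most $4N$. All blocks and layers can reuse $O(2^s)$ ancillas. ∎

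## C Auxiliary Lemmas

**Lemma C.1.** *For every real $\theta$ and integer $b\ge1$, the gate $R(\theta)$ equals, up to phase, a one-qubit rotation circuit with $O(b)$ discrete gates and exactly three rotations. Each of their angles is at most $2^{-b-1}$ in absolute value.*

*Proof.* The map
$$(\alpha_1,\alpha_2,\alpha_3)\mapsto e^{i\alpha_1X}e^{i\alpha_2Y}e^{i\alpha_3Z}$$
is a diffeomorphism from a neighborhood of $0$ onto a neighborhood of $I$ in $SU(2)$. Hence there is an absolute constant $c_1\ge0$ such that every $E\in SU(2)$ with $\|E-I\|\le2^{-b-c_1}$ has this form with $\max_j|\alpha_j|\le2^{-b-1}$.

Take $V$ from Fact 1 with $\|R(\theta)-V\|\le2^{-b-c_1}$, and write $R(\theta)=VE$. It remains to note that
$$e^{i\alpha X}=HR(\alpha)H,\qquad e^{i\alpha Y}=T^2HR(\alpha)H(T^\dagger)^2 .$$
∎

The next lemma combines the gadget of Cleve et al. (2009) with the amplification identity of Berry et al. (2014).

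**Lemma C.2.** *Let $U$ be the product (2), where the $V_j$ are rotation circuits, and suppose that (3) holds. Then $U$ is implemented exactly, with $O(q)$ new ancillas, by a circuit consisting of:*

*(i) two copies of each $V_j$ and one copy of each $V_j^\dagger$;*

*(ii) $O(q)$ further discrete gates;*

*(iii) six layers, each equal to $\bigotimes_{j}R(\varphi_j)$, to $\bigotimes_jR(\varphi_j')$, or to the inverse of one of these.*

*Proof.* Let $\Lambda=|0\rangle\langle0|\otimes I+i|1\rangle\langle1|\otimes Z$. It is a controlled-$Z$ followed by $T^2$ on the control qubit. By (3),
$$\langle0|e^{-i\varphi_j'X}\,\Lambda\,e^{i\varphi_jX}|0\rangle
=\cos\varphi_j\cos\varphi_j'\,I+i\sin\varphi_j\sin\varphi_j'\,Z=\rho_jR(\delta_j),$$
where the bra, the ket and the exponentials refer to the control qubit.

Let $W$ and $F$ be as in Section 2.1, and let $\Pi$ project the control qubits onto $|0^q\rangle$. Each control qubit takes part in only one gate $\Lambda$, and the $V_j$ do not act on the control qubits. Therefore
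$$A:=\Pi W\Pi=\Big(\prod_j\rho_j\Big)U\otimes|0^q\rangle\langle0^q|=\tfrac12\,U\otimes|0^q\rangle\langle0^q| .$$
In particular $A^\dagger A=\Pi/4$. Expanding $F=I-2\Pi$ gives
$$WFW^\dagger FW\Pi=W\Pi-2W\Pi-2A+4WA^\dagger A=-2A .$$
Thus (4) applies $-U$ and returns the control qubits to $|0^q\rangle$.

To implement $F$, compute the conjunction of the negated control bits with Toffoli gates, apply $Z$ to the result, and uncompute. This takes $O(q)$ gates and ancillas. Since $e^{i\varphi X}=HR(\varphi)H$, the circuit (4) consists of the parts listed. ∎

The last lemma is the Hamming weight technique of Gidney (2018).

**Lemma C.3.** *Consider a layer $\bigotimes_{j=1}^qR(\varphi_j)$ in which at most $k$ distinct angles occur. It is implemented exactly with $O(q)$ discrete gates, $O(q)$ ancillas and at most $k(\lfloor\log q\rfloor+1)$ rotations. Their angles have the form $2^i\varphi_j$ with $0\le i\le\lfloor\log q\rfloor$.*

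*Proof.* Treat each angle $\varphi$ separately, and suppose that it occurs on $p$ qubits. On a basis state $|x\rangle$ of these qubits, the rotations apply the phase $e^{i\varphi(p-2|x|)}$, where $|x|$ is the Hamming weight.

Compute the binary digits of $|x|$ as follows. Start with $p_0=p$ bits of weight $1$. Given $p_i$ bits of weight $2^i$, use $\lfloor p_i/2\rfloor$ full or half adders to produce one bit $h_i$ of that weight and $p_{i+1}=\lfloor p_i/2\rfloor$ carry bits. This uses at most $p$ adders, each with $O(1)$ discrete gates and ancillas. It yields
$$|x|=\sum_{i=0}^{\lfloor\log p\rfloor}2^ih_i .$$
Apply $R(2^i\varphi)$ to each $h_i$, and reverse the adders. The resulting phase is $e^{-2i\varphi|x|}$ times a factor independent of $x$, as required. Summing the costs over the distinct angles proves the lemma. ∎
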